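\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\def\ZZ{\mathbb{Z}}
\def\ep{\epsilon}
\def\Es{\operatorname{Es}}
\def\cp{\operatorname{cap}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{The Ball--Witten Bound for Diffusion Limited Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1984 Ball and Witten argued that diffusion limited aggregation (DLA) in $d$ dimensions has fractal dimension at least $d-1$, and that ballistic aggregation has dimension $d$. The best rigorous lower bound for DLA has been Kesten's $(d+1)/2$. In this paper we prove that for every $d\ge3$ the infinite DLA cluster in $\ZZ^d$ has upper mass dimension at least $d-1$. For a positive fraction of the dyadic radii $R$, it has at least $cR^{d-1}$ sites within distance $R$ of the seed, and at least $cR^2\sqrt{\log R}$ when $d=3$. A version of the bound holds near every site, down to logarithmic scales. For DLA on a cylinder with $d\ge 4$ we obtain the exponent $d-2+4/(d+1)$ at every large width. We also prove that ballistic aggregation has radius of order $n^{1/d}$ in every dimension. The main tool bounds the harmonic measure of a site by the expected increment of the Newtonian potential of the aggregate.
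\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the dimension of diffusion limited aggregation (DLA) in $\ZZ^d$, $d\ge 3$. In this model, due to Witten and Sander \cite{WS}, the aggregate starts as $A_0=\{0\}$. At step $n$ a random walk arrives from infinity and stops at the first site $a_n$ adjacent to $A_{n-1}$, and $A_n=A_{n-1}\cup\{a_n\}$. The fractal dimension $D$ is the exponent in the mass--radius relation: the cluster $A_\infty=\bigcup_nA_n$ should have about $R^D$ sites within distance $R$ of the origin.

Ball and Witten \cite{BW} gave a heuristic argument, known as the causality bound, that $D\ge d-1$. An opaque cluster of radius $R$ in a bath of walkers gains mass at rate $R^{d-2}$, while its radius grows at bounded speed. For particles that move on straight lines the same argument gives $D=d$. Simulations, which give $D\approx2.5$ for $d=3$ and $D\approx3.4$ for $d=4$, suggest that $d-1$ is close to the truth in high dimensions \cite{TM}. However, the argument assumes that the cluster is opaque and has a single length scale, and neither is known.

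The rigorous bounds are much weaker. Kesten \cite{K87,K90} proved that the radius of $A_n$ is $O(n^{2/(d+1)})$ for $d\ne3$. For $d=3$ his bound has a logarithmic correction, which Lawler \cite{L} reduced to $O(n^{1/2}(\log n)^{1/4})$. These results give
$$
D\ge \frac{d+1}{2}.
$$
Benjamini and Yadin \cite{BY17} carried Kesten's method to other graphs. Losev and Smirnov \cite{LS} gave a new proof for $d=2,3$ which extends to the dielectric breakdown model. Bosch and Winter \cite{BoW} used the method to prove $D=d$ for ballistic aggregation when $d=2$. To our knowledge the exponent $(d+1)/2$ has not been improved since 1990. See \cite{G,SH} for surveys, and \cite{DJ} for recent work on the boundary and the vacancies of the cluster.

Here we prove $D\ge d-1$ for the upper mass dimension of DLA, and $D=d$ for ballistic aggregation. We start from the approach of Procaccia and Zhang \cite{PZ} to DLA in the upper half plane. They use time reversal to define an unnormalized harmonic measure, take it as the rate of growth, and bound it uniformly over all aggregates. Counting paths then limits the speed of the arms in the resulting time scale. We attach such a clock to every site $z$ and every length $r$. The new observation is that the clock can be read off the aggregate: up to a martingale, it is the Newtonian potential at $z$ of the particles that arrive after $z$. An arm therefore cannot grow $r$ steps from $z$ until this potential is of order $r$. No assumption on opacity or shape is needed.

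We now fix the notation. Let $\|\cdot\|$ be the sup norm on $\ZZ^d$, and let
$$
B(z,r)=\{y\in\ZZ^d:\ \|y-z\|<r\},\qquad g(x)=(1+\|x\|)^{2-d}.
$$
We treat two graphs $\Gamma$ together, each with an initial set $A_0$ and a number $\kappa$:
\begin{itemize}
\item the lattice $\Gamma=\ZZ^d$, with $A_0=\{0\}$ and $\kappa=0$;
\item the cylinder $\Gamma=(\ZZ/L\ZZ)^{d-1}\times\ZZ$, $L\ge3$, with $A_0=\{x: x_d\le0\}$ and $\kappa=L^{1-d}$.
\end{itemize}
Let $\pi:\ZZ^d\to\Gamma$ be the natural projection, and let $\dist$ be the distance that $\|\cdot\|$ induces on $\Gamma$. For $z,y\in\Gamma$ and an integer $r\ge1$, choose any $\tilde z\in\pi^{-1}(z)$ and put
$$
g_r(z,y)=\sum_{\tilde y\in\pi^{-1}(y)\cap B(\tilde z,2r)}g(\tilde y-\tilde z).
$$
On the lattice this is $g(y-z)$ cut off at distance $2r$.

Let $S_n$ be simple random walk and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}f(y)-f(x)$. For a set $F$, write
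$$
\bar\tau_F=\min\{n\ge0:\ S_n\in F\},\qquad \tau_F=\min\{n\ge1:\ S_n\in F\}.
$$
Let $\partial F$ be the outer vertex boundary of $F$, and $\bar F=F\cup\partial F$. An \emph{aggregate} is a connected set $A\supset A_0$ with $A\setminus A_0$ finite. Its harmonic measure $H_A$ is a probability measure on $\partial A$. On the lattice,
$$
H_A(x)=\lim_{\|w\|\to\infty}P_w\big(S_{\bar\tau_{\bar A}}=x\ \big|\ \bar\tau_{\bar A}<\infty\big).
$$
On the cylinder, $H_A$ is the law of $S_{\bar\tau_{\bar A}}$ for a walk started uniformly on a level $\mathcal L_N=\{x_d=N\}$ above $\bar A$, as in \cite{BY08}. In both cases $a_n$ has law $H_{A_{n-1}}$ given $\mathcal F_{n-1}=\sigma(a_1,\dots,a_{n-1})$.

\begin{remark}
Unless stated otherwise, $c$ and $C$ are positive finite constants that depend only on $d$. They may change from line to line. In particular they do not depend on $L$.
\end{remark}

Time reversal identifies $H_A$ as the Laplacian of a nonnegative function.

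\begin{Proposition}\label{prop:potential}
For every aggregate $A$ there is a function $u_A:\Gamma\to[0,\infty)$ such that $u_A=0$ on $\bar A$ and $\Delta u_A=H_A$ on $\Gamma$.
\end{Proposition}

This leads to an upper bound that is uniform over all aggregates.

\begin{Proposition}\label{prop:uniform}
For every aggregate $A$, every $z\in A$, every integer $r\ge1$ and every $x$ with $\dist(x,z)\le r$,
$$
H_A(x)\le C\sum_{y}g_r(z,y)H_A(y).
$$
\end{Proposition}

The sum on the right is the expected contribution of the next particle to the potential at $z$. To use this, let $T(x)=\min\{n: x\in A_n\}$, with $\min\emptyset=\infty$. A \emph{chain} of length $r$ from $z$ is a nearest neighbor path $z=x_0,x_1,\dots,x_r$ such that
$$
T(x_0)<T(x_1)<\dots<T(x_r)<\infty .
$$
Every $x\in A_\infty$ is the end of a chain that starts in $A_0$. We fix one such chain and call it the \emph{ancestral line} of $x$. Let $\sigma(z,r)$ be the minimum of $T(x_r)$ over all chains of length $r$ from $z$. Our form of the causality principle is the following.

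\begin{Proposition}\label{prop:causality}
There is $c_1=c_1(d)>0$ such that for all $z\in\Gamma$ and all integers $r\ge1$ with $\kappa r\le1$, the event
$$
\mathcal B(z,r)=\Big\{\sigma(z,r)<\infty,\ \sum_{T(z)<k\le\sigma(z,r)}g_r(z,a_k)\le c_1r\Big\}
$$
has probability at most $2e^{-c_1r}$.
\end{Proposition}

We can now state the main result. For DLA in $\ZZ^d$ let
$$
M(R)=|A_\infty\cap B(0,R)|,\qquad R_n=\max_{x\in A_n}\|x\|,\qquad
\psi(r)=\begin{cases}\sqrt{\log(e+r)},&d=3,\\ 1,&d\ge4.\end{cases}
$$

\begin{theorem}\label{thm:main}
For DLA in $\ZZ^d$, $d\ge3$, almost surely the set of integers $k\ge 0$ with
\begin{equation}\label{eq:main}
M(2^k)\ge c\,2^{k(d-1)}\psi(2^k)
\end{equation}
has lower density at least $1/d$. In particular, almost surely
$$
\limsup_{R\to\infty}\frac{\log M(R)}{\log R}\ge d-1 .
$$
\end{theorem}

The last quantity is the upper mass dimension of $A_\infty$, see \cite{BT}. So if the exponent $D$ exists, it lies in $[d-1,d]$. For comparison, the bounds of Kesten and Lawler give $M(R)\ge cR^{(d+1)/2}$ for $d\ge4$, and $M(R)\ge cR^2/\sqrt{\log R}$ for $d=3$. The same argument bounds the radius at all large times in terms of the places where the particles land.

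\begin{theorem}\label{thm:radius}
For DLA in $\ZZ^d$, $d\ge3$, almost surely for all large $n$,
\begin{equation}\label{eq:radius}
R_n\,\psi(R_n)\le C\sum_{k=1}^n\|a_k\|^{2-d}.
\end{equation}
Consequently the upper and lower limits $\overline\beta$ and $\underline\beta$ of $\log\|a_n\|/\log n$ satisfy
$$
\overline\beta+(d-2)\underline\beta\le1 .
$$
On the event that they are equal, $R_n\le n^{1/(d-1)+o(1)}$.
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:main} for every large $k$. Nor do we prove $R_n\le n^{1/(d-1)+o(1)}$ unconditionally, since we cannot exclude a few thin arms that run far ahead of a core which is still growing. These stronger forms of the Ball--Witten prediction remain open.
\end{remark}

The mass found in Theorem \ref{thm:main} is not special to the seed. Part (ii) of the next theorem is a local form of Kesten's bound.

\begin{theorem}\label{thm:local}
For DLA in $\ZZ^d$, $d\ge3$, almost surely the following hold for all but finitely many pairs $(x,r)$ with $x\in A_\infty$ and $r\ge C\log(2+\|x\|)$ an integer.
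\begin{enumerate}[(i)]
\item There are $z\in A_\infty$ with $\|z-x\|\le r$ and $\rho\in[c\sqrt r,4r]$ such that $|A_\infty\cap B(z,\rho)|\ge c\rho^{d-1}$.
\item If $d\ge4$, then $|A_\infty\cap B(x,5r)|\ge cr^{(d+1)/2}$.
\end{enumerate}
\end{theorem}

On the cylinder we can bound the growth rate itself, with no exceptional scales. Let $\nu_m$ be the first $n$ for which $A_n$ meets $\mathcal L_m$. Here the dimension is defined by $\nu_m\approx mL^{D-1}$ for large $m$, so the next result says that $D\ge d-2+4/(d+1)$. This is larger than $(d+1)/2$ for every $d\ge4$.

\begin{theorem}\label{thm:cylinder}
For DLA on the cylinder with $d\ge4$, and all $L\ge3$ and $m\ge5L^2$,
$$
P\Big(\nu_m\ge c\,m\,L^{\,d-3+\frac4{d+1}}\Big)\ge1-Ce^{-cL}.
$$
\end{theorem}

Finally we turn to ballistic aggregation in $\ZZ^d$, as defined in \cite{BoW}. For $F\subset\ZZ^d$ let $Q(F)=F+[-\frac12,\frac12]^d$. Start from $A_0=\{0\}$. Given $A_{n-1}$, sample a directed line from the isometry invariant measure, conditioned to meet $Q(\partial A_{n-1})$. Then add the site $a_n\in\partial A_{n-1}$ whose cube the line meets first.

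\begin{theorem}\label{thm:ballistic}
For ballistic aggregation in $\ZZ^d$, $d\ge2$, almost surely for all large $n$,
$$
\tfrac12\big(n^{1/d}-1\big)\le \max_{x\in A_n}\|x\|\le6d^{5/2}n^{1/d}.
$$
\end{theorem}

The rest of the paper is organized as follows. Section \ref{sec:harmonic} proves Propositions \ref{prop:potential} and \ref{prop:uniform}, together with a sharper bound for $d=3$. Section \ref{sec:clock} proves Proposition \ref{prop:causality}. Theorems \ref{thm:main} and \ref{thm:radius} are proved in Section \ref{sec:mass}, Theorems \ref{thm:local} and \ref{thm:cylinder} in Section \ref{sec:local}, and Theorem \ref{thm:ballistic} in Section \ref{sec:ballistic}.

\section{Upper bounds on harmonic measure}\label{sec:harmonic}

Let $G(x)$ be the expected number of visits to $x$ by a walk in $\ZZ^d$ started at $0$. For a finite $F\subset\ZZ^d$ let $\Es_F(x)=P_x(\tau_F=\infty)\mathbf 1_{x\in F}$ and $\cp(F)=\sum_x\Es_F(x)$. We use four standard facts for $d\ge3$, see \cite[Chapters 4 and 6]{LL}.
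\begin{enumerate}[(F1)]
\item $c\,g(x)\le G(x)\le C\,g(x)$ for all $x$.
\item Last exit decomposition: $P_y(\bar\tau_F<\infty)=\sum_xG(x-y)\Es_F(x)$.
\item On the lattice, $H_A=\Es_{\bar A}/\cp(\bar A)$.
\item Harnack inequality: if $h\ge0$ on $\overline{B(z,2r)}$ and $\Delta h=0$ on $B(z,2r)$, then $h(x)\le Ch(z)$ whenever $\|x-z\|\le r$.
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:potential}}

On the lattice take $u_A(y)=P_y(\bar\tau_{\bar A}=\infty)/\cp(\bar A)$. This function vanishes on $\bar A$. By conditioning on the first step, it is harmonic off $\bar A$, and $\Delta u_A=\Es_{\bar A}/\cp(\bar A)$ on $\bar A$. Now apply (F3).

On the cylinder we follow the construction of the stationary harmonic measure in \cite[Section 2]{PZ}. Start the walk uniformly on a level $\mathcal L_N$ above both $y$ and $\bar A$, and let $u_A(y)$ be its expected number of visits to $y$ strictly before $\bar\tau_{\bar A}$. This is finite, and it is zero for $y\in\bar A$. A walk started uniformly on $\mathcal L_{N+1}$ reaches $\mathcal L_N$ almost surely, at a uniform site. Hence neither $u_A(y)$ nor $H_A$ depends on $N$.

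Fix $x$, and take $N$ above $\bar A$ and all neighbors of $x$. Then $\frac1{2d}\sum_{y\sim x}u_A(y)$ is the expected number of times $1\le n\le\bar\tau_{\bar A}$ with $S_n=x$. This equals $u_A(x)$ if $x\notin\bar A$, and $H_A(x)$ if $x\in\bar A$. In both cases $\Delta u_A(x)=H_A(x)$. \qed

\subsection{Proof of Proposition \ref{prop:uniform}}

Choose lifts $\tilde z,\tilde x\in\ZZ^d$ of $z,x$ with $\|\tilde x-\tilde z\|\le r$, and let $U=B(\tilde z,2r)$. The function $u=u_A\circ\pi$ is nonnegative and satisfies $\Delta u=H_A\circ\pi$. Let $h(y)=E_y[u(S_{\bar\tau_{U^c}})]$, which is nonnegative and harmonic in $U$. Let $G_U$ be the Green function of the walk killed on leaving $U$. Optional stopping gives
$$
h(y)=u(y)+\sum_{w\in U}G_U(y,w)H_A(\pi w),\qquad y\in U.
$$
Since $G_U(\tilde x,\tilde x)\ge1$, we have $H_A(x)\le h(\tilde x)$. Since $z\in A$, we have $u(\tilde z)=0$, so by (F1)
$$
h(\tilde z)\le C\sum_{w\in U}g(w-\tilde z)H_A(\pi w)=C\sum_yg_r(z,y)H_A(y).
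$$
Finally $h(\tilde x)\le Ch(\tilde z)$ by (F4). \qed

\subsection{Harmonic measure along a path}

On the lattice there is an exact version of Proposition \ref{prop:uniform} with $z=0$ and $r=\infty$. By (F2) with $y=0\in\bar A$ and (F3), we have $\sum_yG(y)H_A(y)=1/\cp(\bar A)$. Therefore
\begin{equation}\label{eq:exact}
H_A(x)=\Es_{\bar A}(x)\sum_yG(y)H_A(y).
\end{equation}
When $d=3$, the escape probability is small at most sites of any path. We show this with capacity increments, an idea taken from \cite{LS}.

\begin{lemma}\label{lem:path}
Let $x_0,\dots,x_r$ be a self-avoiding nearest neighbor path in $\ZZ^d$. There is a set $I\subset\{1,\dots,r\}$ with $|I|\ge r/2$ such that for every $j\in I$ and every aggregate $A\supset\{x_0,\dots,x_{j-1}\}$,
$$
H_A(x_j)\le\frac{C}{\psi(r)}\sum_yG(y)H_A(y).
$$
\end{lemma}

\begin{proof}
For $d\ge4$ this follows from \eqref{eq:exact}, since $\Es_{\bar A}\le 1$. Let $d=3$, and put $F_j=\{x_0,\dots,x_j\}$ and $\ep_j=\Es_{F_j}(x_j)$. If $A\supset F_{j-1}$ then $\bar A\supset F_j$, so $\Es_{\bar A}(x_j)\le\ep_j$. By \eqref{eq:exact} and Markov's inequality it suffices to prove
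\begin{equation}\label{eq:squares}
\sum_{j=1}^r\ep_j^2\le\cp(F_r)\le\frac{Cr}{\log(e+r)}.
\end{equation}
Using (F2) twice and the symmetry of $G$,
$$
\sum_{y}\Es_{F_j}(y)P_y(\bar\tau_{F_{j-1}}<\infty)=\sum_x\Es_{F_{j-1}}(x)P_x(\bar\tau_{F_j}<\infty)=\cp(F_{j-1}).
$$
Hence $\cp(F_j)-\cp(F_{j-1})=\ep_jP_{x_j}(\bar\tau_{F_{j-1}}=\infty)\ge\ep_j^2$, which gives the first inequality in \eqref{eq:squares}. For the second, sum (F2) over $y\in F_r$ and use $\|x_i-x_j\|\le|i-j|$ and (F1):
$$
r+1=\sum_{i=0}^r\Es_{F_r}(x_i)\sum_{j=0}^rG(x_i-x_j)\ge c\log(e+r)\cp(F_r).
$$
\end{proof}

\section{Growth of arms and growth of the potential}\label{sec:clock}

We prove a general lemma that turns the bounds of Section \ref{sec:harmonic} into statements about the process. The proof has three steps.
\begin{enumerate}[(i)]
\item We use the sum of the conditional means of $f(a_k)$ as a clock.
\item In this clock the arms have bounded speed. This is Kesten's path counting \cite{K87}, in the role that the dominating process plays in \cite[Section 6]{PZ}.
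\item The sum of the values $f(a_k)$ cannot lag far behind the clock.
\end{enumerate}
Martingales obtained by summing a Green function or a harmonic function over a cluster are familiar from internal DLA, see for example \cite{JLS}.

\subsection{A comparison lemma}

Put $\theta=(2de^2)^2$.

\begin{lemma}\label{lem:clock}
Let $z\in\Gamma$, let $r\ge1$ be an integer, let $\ep,K>0$, and let $f:\Gamma\to[0,K]$. Suppose that for each self-avoiding nearest neighbor path $\gamma=(x_0=z,x_1,\dots,x_r)$ there is a set $I_\gamma\subset\{1,\dots,r\}$ with $|I_\gamma|\ge r/2$ such that
\begin{equation}\label{eq:hyp}
H_A(x_j)\le\ep\sum_yf(y)H_A(y)
\end{equation}
for all $j\in I_\gamma$ and all aggregates $A\supset\{x_0,\dots,x_{j-1}\}$. Then, with $\sigma=\sigma(z,r)$ and $s=r/(\theta\ep)$,
$$
P\Big(\sigma<\infty,\ \sum_{T(z)<k\le\sigma}f(a_k)\le\frac s4\Big)\le e^{-r}+e^{-s/(4K)}.
$$
\end{lemma}

\begin{proof}
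The event $\{T(z)<k\}$ belongs to $\mathcal F_{k-1}$. Define
$$
X_k=\mathbf 1_{T(z)<k}\,f(a_k),\qquad
\phi_k=E[X_k|\mathcal F_{k-1}]=\mathbf 1_{T(z)<k}\sum_yf(y)H_{A_{k-1}}(y),
$$
and let $W_n=\sum_{k=1}^nX_k$ and $\Phi_n=\sum_{k=1}^n\phi_k$. We will use twice that a nonnegative supermartingale started at $1$ ever reaches a level $\lambda$ with probability at most $1/\lambda$.

Fix a path $\gamma$. Let $J_n$ be the largest $j\le r$ with $T(x_0)<\dots<T(x_j)\le n$, and let $J_n=0$ if $T(z)>n$. Then $J_0=0$, and $J_n$ increases by at most one at each step. Let $N_n=|I_\gamma\cap[1,J_n]|$. For $N_k=N_{k-1}+1$ to hold, we need $T(z)<k$, $j:=J_{k-1}+1\in I_\gamma$, and $a_k=x_j$. The first two conditions are $\mathcal F_{k-1}$-measurable, and they imply $x_0,\dots,x_{j-1}\in A_{k-1}$. So \eqref{eq:hyp} gives
$$
E\big[\theta^{N_k-N_{k-1}}\big|\mathcal F_{k-1}\big]\le1+\theta\ep\phi_k\le e^{\theta\ep\phi_k}.
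$$
Thus $Y^\gamma_n=\theta^{N_n}e^{-\theta\ep\Phi_n}$ is a supermartingale started at $1$.

Suppose that $\sigma<\infty$ and $\Phi_\sigma\le s$. Chains are self-avoiding, so some $\gamma$ has $J_\sigma=r$, and for this path
$$
Y_\sigma^\gamma\ge\theta^{r/2}e^{-r}=(2de)^r .
$$
There are at most $(2d)^r$ paths. Hence
\begin{equation}\label{eq:speed}
P(\sigma<\infty,\ \Phi_\sigma\le s)\le e^{-r}.
\end{equation}

Next, $e^{-t}\le1-t/2$ for $t\in[0,1]$, so
$$
E\big[e^{-X_k/K}\big|\mathcal F_{k-1}\big]\le1-\frac{\phi_k}{2K}\le e^{-\phi_k/(2K)}.
$$
Thus $\exp\big((\Phi_n/2-W_n)/K\big)$ is also a supermartingale started at $1$, and
\begin{equation}\label{eq:lag}
P\big(\Phi_n>s\text{ and }W_n\le s/4\text{ for some }n\big)\le e^{-s/(4K)}.
\end{equation}
Adding \eqref{eq:speed} and \eqref{eq:lag} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:causality}}

We first check that
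\begin{equation}\label{eq:kernel}
g_r(z,y)\le\big(1+\dist(z,y)\big)^{2-d}+C\kappa r .
\end{equation}
On the lattice this is clear. On the cylinder, let $\tilde y$ be a lift of $y$ whose first $d-1$ coordinates are within $L/2$ of those of $\tilde z$. It contributes at most the first term. The other lifts are $\tilde y+(Lv,0)$ with $v\in\ZZ^{d-1}\setminus\{0\}$, and their distance from $\tilde z$ is at least $L\|v\|/2$. Together they contribute at most
$$
C\sum_{0<\|v\|<4r/L}(L\|v\|)^{2-d}\le CL^{2-d}\,\frac rL=C\kappa r .
$$

Since $\kappa r\le1$, the function $f=g_r(z,\cdot)$ is bounded by a constant $K=K(d)\ge1$. By Proposition \ref{prop:uniform}, condition \eqref{eq:hyp} holds with $I_\gamma=\{1,\dots,r\}$ and a constant $\ep=\ep(d)$. Lemma \ref{lem:clock} now gives the claim with $c_1=\min\{1,(4\theta\ep K)^{-1}\}$. \qed

\section{Mass dimension of DLA in $\ZZ^d$}\label{sec:mass}

\subsection{Proof of Theorem \ref{thm:radius}}

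The cluster $A_\infty$ is infinite, so it has arbitrarily long ancestral lines, and $\sigma(0,r)<\infty$ for every $r$. By Lemma \ref{lem:path}, we may apply Lemma \ref{lem:clock} with $z=0$, $f=G$, $K=G(0)$ and $\ep=C/\psi(r)$. The resulting probabilities are summable in $r$. By (F1) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:seed}
\sum_{k=1}^{\sigma(0,r)}g(a_k)\ge c\,r\,\psi(r)\qquad\text{for all large }r.
\end{equation}
A site of $A_n$ with norm $R_n$ has an ancestral line of length at least $R_n$. Hence $\sigma(0,R_n)\le n$. Since $R_n\to\infty$, \eqref{eq:seed} gives \eqref{eq:radius}.

For the second claim, note that $\overline\beta=\limsup_n\log R_n/\log n\ge1/d$. If $b<\underline\beta$, then $\|a_k\|\ge k^b$ for all large $k$, so \eqref{eq:radius} gives $\overline\beta\le\max\{0,1-(d-2)b\}$. Because $\overline\beta>0$, this means $\overline\beta\le1-(d-2)b$. Now let $b\uparrow\underline\beta$. \qed

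\subsection{From potential to mass}

The next lemma is deterministic.

\begin{lemma}\label{lem:dyadic}
For every $\lambda>0$ there is $c=c(d,\lambda)>0$ with the following property. Let $F\subset\ZZ^d$, $z\in\ZZ^d$ and $w\ge1$, and let $\ell\ge0$ be an integer such that
$$
\sum_{y\in F\cap B(z,2^\ell)}g(y-z)\ge\lambda w2^\ell .
$$
Then there are integers $0\le k\le k^*\le \ell$ such that
$$
|F\cap B(z,2^i)|\ge c\,w\,2^{i(d-1)}\qquad\text{for }k\le i\le k^*,
$$
and moreover $k^*-k+1\ge(\ell-k+1)/d$ and $2^{k^*}\ge c\,2^{\ell/2}$.
\end{lemma}

\begin{proof}
Put $m_i=2^{-i(d-1)}|F\cap B(z,2^i)|$, so that $m_i\le2^{d+i}$. If $i\ge0$ is the least integer with $y\in B(z,2^i)$, then $g(y-z)\le2^{(1-i)(d-2)}$. The hypothesis therefore gives
$$
\lambda w\le2^{d-2}\sum_{i=0}^\ell m_i2^{i-\ell}.
$$
Let $c_2=\lambda2^{2-d}(1-2^{-1/d})$. There must be a $k\le\ell$ with
\begin{equation}\label{eq:peak}
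m_k\ge c_2\,w\,2^{(\ell-k)(d-1)/d}.
\end{equation}
Otherwise the right side of the previous display would be less than $2^{d-2}c_2w\sum_{j\ge0}2^{-j/d}=\lambda w$.

Set $k^*=k+\lfloor(\ell-k)/d\rfloor$, so that $k^*-k+1\ge(\ell-k+1)/d$. For $k\le i\le k^*$, the inclusion $B(z,2^k)\subset B(z,2^i)$ and \eqref{eq:peak} give
$$
m_i\ge2^{-(i-k)(d-1)}m_k\ge c_2w .
$$
Finally, by \eqref{eq:peak} again,
$$
2^{\ell-k^*}\le2\cdot2^{(\ell-k)(d-1)/d}\le\frac{2m_k}{c_2}\le\frac{2^{d+1}}{c_2}\,2^{k^*},
$$
which is the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

If $x\in A_\infty$ and $\|x\|>r$, the ancestral line of $x$ has more than $r$ steps, so $\sigma(0,r)<T(x)$. Hence every site in the sum \eqref{eq:seed} has norm at most $r$. Take $r=2^\ell-1$. We obtain a constant $\lambda=\lambda(d)>0$ and an almost surely finite $\ell_0$ such that
$$
\sum_{y\in A_\infty\cap B(0,2^\ell)}g(y)\ge\lambda\,\psi(2^\ell)\,2^\ell\qquad\text{for all }\ell\ge\ell_0 .
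$$

Call an integer \emph{good} if it satisfies \eqref{eq:main} with the constant $c(d,\lambda)$ of Lemma \ref{lem:dyadic}. Apply that lemma with $w=\psi(2^\ell)$, and recall that $\psi$ is nondecreasing. It shows that every $\ell\ge\ell_0$ is the right end of an interval $[k,\ell]$ in which at least a fraction $1/d$ of the integers are good.

Remove this interval from $[0,\ell]$, and repeat with $k-1$ in place of $\ell$ until the right end is below $\ell_0$. The removed intervals are disjoint and cover $[\ell_0,\ell]$. So $[0,\ell]$ contains at least $(\ell-\ell_0+1)/d$ good integers, and the theorem follows. \qed

\section{Local bounds and DLA on the cylinder}\label{sec:local}

\subsection{Mass around an arm}

Proposition \ref{prop:causality} applies at every site of an arm. When $d\ge4$, the contributions of one particle to the potentials along the arm are summable, and this forces many particles.

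\begin{lemma}\label{lem:arm}
Let $d\ge4$, and let $z_1,\dots,z_r\in\Gamma$ satisfy $\dist(z_i,z_j)\ge|i-j|$. If a finite set $F\subset\Gamma$ satisfies $\sum_{y\in F}g_r(z_j,y)\ge c_1r$ for every $j$, then
$$
|F|\ge c\min\big\{r^{(d+1)/2},\ 1/\kappa\big\},
$$
where $1/0=\infty$.
\end{lemma}

\begin{proof}
The set $F$ is nonempty, so we may assume that $r$ is large. There is a constant $C_2$ such that for all $w\ge1$ and all $j$,
$$
\sum_{y:\ \dist(z_j,y)<w}\big(1+\dist(z_j,y)\big)^{2-d}\le C_2w^2 .
$$
For any $y$ and $t\ge1$, at most $2t+1$ of the points $z_j$ are within distance $t$ of $y$. Summing over dyadic $t\ge w$ and using $d\ge4$,
$$
\sum_{j:\ \dist(z_j,y)\ge w}\big(1+\dist(z_j,y)\big)^{2-d}\le Cw^{3-d}.
$$
Now sum the hypothesis over $j$ and use \eqref{eq:kernel}:
$$
c_1r^2\le C_2rw^2+C|F|\big(w^{3-d}+\kappa r^2\big).
$$
The choice $w=\sqrt{c_1r/(2C_2)}$ gives $1\le C|F|\big(r^{-(d+1)/2}+\kappa\big)$.
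\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $\mathcal E(x,r)$ be the union of the events $\mathcal B(z,r)$ over $\|z-x\|\le3r$. By Proposition \ref{prop:causality}, its probability is at most $Cr^de^{-c_1r}$. This is summable over $x\in\ZZ^d$ and $r\ge C\log(2+\|x\|)$ if the last constant is large enough. By the Borel--Cantelli lemma, it suffices to prove (i) and (ii) when $x\in A_\infty$ and $\mathcal E(x,r)$ does not occur. In that case every $z$ with $\|z-x\|\le3r$ and $\sigma(z,r)<\infty$ satisfies
\begin{equation}\label{eq:localpot}
\sum_{y\in A_\infty\cap B(z,2r)}g(y-z)\ge c_1r .
\end{equation}

(i) If the ancestral line of $x$ has length at least $r$, let $z$ be the site $r$ steps before $x$ on it. Otherwise $\|x\|<r$, and we let $z=0$. In both cases $\|z-x\|\le r$ and \eqref{eq:localpot} holds. Apply Lemma \ref{lem:dyadic} with $2r\le2^\ell<4r$, $w=1$ and $\lambda=c_1/4$, and take $\rho=2^{k^*}$.

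(ii) If $\|x\|\ge2r$, choose $z_1,\dots,z_r$ on the ancestral line of $x$ with $\|z_j-x\|=r+j$. If $\|x\|<2r$, choose them with $\|z_j\|=j$ on the ancestral line of some site of norm at least $2r$. In both cases $\|z_i-z_j\|\ge|i-j|$ and $\|z_j-x\|\le3r$, and the line continues for at least $r$ steps after $z_j$. So \eqref{eq:localpot} holds at each $z_j$, and Lemma \ref{lem:arm} applies to $F=A_\infty\cap B(x,5r)$. \qed

\subsection{Proof of Theorem \ref{thm:cylinder}}

Let $r=\lceil L^{2(d-1)/(d+1)}\rceil$. Then $L\le r\le L^2$, so $\kappa r\le1$. Also $r^{(d+1)/2}\ge L^{d-1}=1/\kappa$. Let $q=\lfloor m/(5r)\rfloor\ge1$, and consider the disjoint slabs
$$
\Sigma_i=\{x\in\Gamma:\ 5ri<x_d\le5r(i+1)\},\qquad 0\le i<q .
$$
Call $\Sigma_i$ \emph{bad} if $\mathcal B(z,r)$ occurs for some $z\in\Sigma_i$. By Proposition \ref{prop:causality}, this has probability at most $10rL^{d-1}e^{-c_1r}\le Ce^{-cL}$. By Markov's inequality, with probability at least $1-Ce^{-cL}$ no more than half of the slabs are bad.

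Suppose that $\Sigma_i$ is not bad. The ancestral line of $a_{\nu_m}$ visits every height from $0$ to $m$. For $1\le j\le r$, let $z_j$ be a site of this line at height $5ri+2r+j$. Then $\dist(z_j,z_{j'})\ge|j-j'|$. The line continues for at least $r$ steps after $z_j$, so $\sigma(z_j,r)\le\nu_m$. The function $g_r(z_j,\cdot)$ vanishes outside $\Sigma_i$. Since $\mathcal B(z_j,r)$ does not occur, Lemma \ref{lem:arm} applies to $F=A_{\nu_m}\cap\Sigma_i$ and gives $|F|\ge cL^{d-1}$.

Summing over the slabs that are not bad, with probability at least $1-Ce^{-cL}$ we have
$$
\nu_m\ge c\,q\,L^{d-1}\ge c\,m\,L^{\,d-1-\frac{2(d-1)}{d+1}}=c\,m\,L^{\,d-3+\frac4{d+1}},
$$
as claimed. \qed

\section{Growth estimate for ballistic aggregation}\label{sec:ballistic}

As in \cite{BoW}, we bound the attachment probabilities and then count paths. The improvement comes from bounding the shadow of the aggregate in terms of its volume.

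\subsection{Upper bound on the attachment probabilities}

For a unit vector $v$, let $\Pi_v$ be the orthogonal projection onto $v^\perp$. The Loomis--Whitney inequality \cite{LW} states that for a compact $E\subset\mathbb R^d$ and an orthonormal basis $v_1,\dots,v_d$,
$$
\operatorname{vol}_d(E)^{d-1}\le\prod_{i=1}^d\operatorname{vol}_{d-1}(\Pi_{v_i}E).
$$

\begin{lemma}\label{lem:shadow}
In ballistic aggregation, for every $k\ge1$ and every $x\in\ZZ^d$,
$$
P(a_k=x\,|\,\mathcal F_{k-1})\le p_k:=\sqrt d\;k^{-(d-1)/d}.
$$
\end{lemma}

\begin{proof}
With a suitable normalization, the invariant measure of the directed lines that meet $E$ is
$$
\Lambda(E)=\int\operatorname{vol}_{d-1}(\Pi_vE)\,dv ,
$$
where $dv$ is the uniform probability measure on the sphere. By the Loomis--Whitney inequality and the inequality of arithmetic and geometric means,
$$
\frac1d\sum_{i=1}^d\operatorname{vol}_{d-1}(\Pi_{v_i}E)\ge\operatorname{vol}_d(E)^{(d-1)/d}.
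$$
Averaging over a uniformly random basis gives $\Lambda(E)\ge\operatorname{vol}_d(E)^{(d-1)/d}$.

Almost every line passes from one unit cube to the next through a common $(d-1)$-dimensional face. So almost every line that meets $Q(A_{k-1})$ also meets $Q(\partial A_{k-1})$. As $|A_{k-1}|=k$, we get $\Lambda(Q(\partial A_{k-1}))\ge k^{(d-1)/d}$. On the other hand, $a_k=x$ requires the line to meet the cube $Q(\{x\})$. The projection of this cube along $v$ has volume $\|v\|_1\le\sqrt d$, so $\Lambda(Q(\{x\}))\le\sqrt d$. Dividing the two bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ballistic}}

Write $R_n=\max_{x\in A_n}\|x\|$. The lower bound follows from $n+1\le(2R_n+1)^d$.

If $R_n\ge r$, then some chain of length $r$ from $0$ is complete by time $n$. We sum over the path and over the times at which its sites are added. By Lemma \ref{lem:shadow},
$$
P(R_n\ge r)\le(2d)^r\sum_{1\le k_1<\dots<k_r\le n}p_{k_1}\cdots p_{k_r}
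\le\frac{(2d)^r}{r!}\Big(\sum_{k=1}^np_k\Big)^r
\le\Big(\frac{2e\,d^{5/2}n^{1/d}}{r}\Big)^r .
$$
The last step uses $\sum_{k\le n}p_k\le d^{3/2}n^{1/d}$ and $r!\ge(r/e)^r$. For $r=\lceil6d^{5/2}n^{1/d}\rceil$ the right side is at most $(e/3)^r$, which is summable in $n$. The Borel--Cantelli lemma completes the proof. \qed

\end{document}
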